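# Diffeomorphism groups of four-manifolds are uniformly perfect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a smooth manifold of even dimension $n\ge 4$. We prove that every element of $\mathrm{Diff}_c(M)_0$, and even of its universal cover, is a product of nine commutators. If $M$ is connected, then $\mathrm{Diff}_c(M)_0$ is uniformly simple, so every conjugation-invariant norm on it is bounded. This settles dimension four, the last open dimension in the problem studied by Burago–Ivanov–Polterovich and Tsuboi. In even dimensions $n\geq 6$ it replaces bounds that depend on the manifold by an absolute constant.

## 1. Introduction

Let $M$ be a smooth manifold without boundary. Let $\mathrm{Diff}_c(M)_0$ be the group of $C^\infty$ diffeomorphisms that are isotopic to the identity through a compactly supported isotopy. For closed $M$ we write $\mathrm{Diff}_0(M)$. By Thurston's theorem this group is perfect, and it is simple when $M$ is connected.

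A group is called

- *uniformly perfect* if its elements are products of a bounded number of commutators;
- *bounded* if every conjugation-invariant norm on it is bounded;
- *uniformly simple* if there is a $k$ such that, for every $g\neq1$, every element is a product of at most $k$ conjugates of $g^{\pm1}$.

The problem of deciding for which $M$ these properties hold goes back to Burago, Ivanov and Polterovich [BIP] and to Tsuboi [T1].

### Previous results

Let $M$ be closed and connected.

- Burago, Ivanov and Polterovich [BIP] proved boundedness and uniform perfectness for spheres and for 3-manifolds.
- Tsuboi [T1, T2] proved uniform perfectness and uniform simplicity in all odd dimensions, and for $2m$-manifolds having a handle decomposition without $m$-handles. Four commutators suffice in the first case and three in the second (see [FRY, Theorem A]).
- For $\dim M=2m\ge6$, Tsuboi [T3] proved both properties using the Whitney trick. His bound is $4k+11$ commutators, where $k$ is the number of $m$-simplices in a triangulation of $M$. Fukui, Rybicki and Yagasaki [FRY] improved it to $2k+7$. They also treated several classes of open manifolds.
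- For surfaces the answer is different. Bowden, Hensel and Webb [BHW] constructed unbounded quasimorphisms for orientable surfaces of positive genus. After further work of Kimura–Kuno [KK] and Böke [Bö], the sphere is known to be the only closed surface for which the group is bounded.

In dimension four these results cover only manifolds without 2-handles. They do not apply to $\mathbb{CP}^2$, $S^2\times S^2$, $T^4$, or any other closed 4-manifold with $b_2\ne0$.

### New results

**Theorem A.** *Let $M$ be a smooth manifold without boundary, of even dimension $n\ge4$. Every element of the universal cover of $\mathrm{Diff}_c(M)_0$ is a product of $9$ commutators. In particular the same holds in $\mathrm{Diff}_c(M)_0$, and every quasimorphism on either group is bounded.*

No compactness, connectedness or orientability is assumed.

**Theorem B.** *Suppose in addition that $M$ is connected, and let $f\in \mathrm{Diff}_c(M)_0$.*

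1. *$f$ is a product of at most $24n+28$ diffeomorphisms, each compactly supported and isotopic to the identity in an open subset diffeomorphic to $\mathbb R^n$.*
2. *For every $g\neq \mathrm{id}$ in $\mathrm{Diff}_c(M)_0$, the element $f$ is a product of at most $192n+224$ conjugates of $g^{\pm1}$.*

*Thus $\mathrm{Diff}_c(M)_0$ is uniformly simple and bounded.*

We have not optimised the constants, but linear growth in $n$ is necessary in Theorem B. Indeed, $T^n$ cannot be covered by $n$ contractible open sets, so a nontrivial translation needs at least $n+1$ factors in (1).

Together with the results quoted above, Theorem B completes the classification.

**Corollary C.** *For a closed connected smooth manifold $M$, the group $\mathrm{Diff}_0(M)$ is unbounded if and only if $M$ is a surface other than $S^2$.*

The statement about the universal cover rules out Milnor–Wood inequalities over surfaces.

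**Corollary D.** *Let $M$ be closed, of even dimension $n\geq4$. Every $M$-bundle with structure group $\mathrm{Diff}_0(M)$ over a closed oriented surface of genus at least $9$ admits a flat structure. For every nonzero homomorphism $\pi_1\mathrm{Diff}_0(M)\to\mathbb R$, the associated class in $H^2(\mathrm{Diff}_0(M)^\delta;\mathbb R)$ is unbounded.*

Section 6 also treats finite regularity and noncompact supports.

### Method

Our use of commuting conjugates resembles Bowden's proof that a stable Euler class is unbounded [Bo, Lemma 3.9, Proposition 4.4, Theorem 4.5]. He passes to the corresponding central extension and studies commutator length there. Following Kotschick [Ko], he uses subgroups with arbitrarily many commuting conjugates, and he combines this with relations of bounded length, namely lantern relations.

We work in the universal cover of $\mathrm{Diff}_c(M)_0$. The subgroups with commuting conjugates are those supported in open sets with a spine of dimension less than $n/2$, as in [BIP, T1]. The relation of bounded length is our main technical result, Theorem 4.1: every element is a product of eight elements of such subgroups.

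The obstacle to such a factorisation is that one middle-dimensional submanifold $X$ crosses another, $Y$, many times during an isotopy. We do not try to remove these intersections. Instead we arrange that all of them are created simultaneously in disjoint balls, and that all cancellations are also simultaneous. In between, $X$ stays transverse to $Y$. That part of the motion is therefore induced by an isotopy preserving $Y$, and it costs only two factors.

The idea of doing all finger moves before all Whitney moves comes from four-dimensional pseudoisotopy theory; see Quinn [Q]. We prove the version we need in Section 3.

## 2. Conventions and standard tools

Throughout, $n=2m\ge4$ and $[a,b]=aba^{-1}b^{-1}$. A *proper submanifold* is a submanifold without boundary that is a closed subset.

An *isotopy* of $M$ is a smooth family $(f_t)_{t\in[0,1]}$ of diffeomorphisms, all supported in one compact set, with $f_0=\mathrm{id}$. Let $G(M)$ be the group of isotopies modulo compactly supported homotopies with fixed endpoints. It is the universal cover of $\mathrm{Diff}_c(M)_0$, and it acts on $M$ through time-one maps.

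A *path* in $G(M)$ means a lift of a smooth compactly supported family of diffeomorphisms. Thus an isotopy determines a path $t\mapsto f_t$ starting at $1$.

We use two kinds of subgroups of $G(M)$.

- For $U\subset M$ open, $G_U$ is the image of $G(U)$.
- For a proper submanifold $X$, $G[X]$ consists of the classes of isotopies with $f_t(X)=X$ for **all** $t$.

For $g\in G(M)$ we have
$$gG_Ug^{-1}=G_{gU},\qquad gG[X]g^{-1}=G[gX],$$
because $(g_tf_tg_t^{-1})$ is homotopic to $(g_1f_tg_1^{-1})$. If $U\cap V=\emptyset$, then $G_U$ and $G_V$ commute.

**Theorem 2.1** (Thurston [Th]; see [Ba, Chapter 2]). *The group $G(U)$ is perfect for every manifold $U$.*

**General position.** We say that a set has *dimension at most $d$* if it lies in a countable union of smooth images of manifolds of dimension at most $d$.

Given a compact set $S\subset M$, choose a finite-dimensional space $\mathcal V$ of compactly supported vector fields spanning $T_pM$ for all $p\in S$. Write $e^v$ for the time-one flow of $v$. For $p$ near $S$, the map $v\mapsto e^v(p)$ is a submersion near $0$. By parametric transversality, the following hold for almost every small $v\in\mathcal V$.

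- If $Z\subset S$ and $L\subset M$ are given, with $\dim Z+\dim L<n$, then $e^v(Z)\cap L=\emptyset$.
- If $D,D'$ are given submanifolds, then $e^v(D)$ is transverse to $D'$ at all points of $S$.

**Lemma 2.2.** *Let $(f_t)$ be an isotopy supported in a compact set $S$. Let $L,L'\subset M$ be closed sets with $f_t(L\cap S)\cap L'=\emptyset$ for all $t$. Then $f_1\in G_{M\setminus L'}\,G_{M\setminus L}$.*

*Proof.* Let $\xi_t$ be the vector field generating $f_t$. Choose a function $\rho$, compactly supported in $M\setminus L'$, that equals $1$ near the compact set $\bigcup_t f_t(L\cap S)$. Let $a_t$ be the isotopy generated by $\rho\xi_t$. It is supported in $M\setminus L'$.

There is an open neighbourhood $V$ of $L\cap S$ on which $a_t=f_t$ for all $t$. Both isotopies are the identity outside $S$. Hence $a_t^{-1}f_t$ is supported in the compact set $S\setminus V$, which misses $L$. ∎

Let $T$ be an open neighbourhood of a proper submanifold $X$. Applying the lemma with $L=X$ and $L'=M\setminus T$, and then taking inverses, gives
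$$G[X]\subset G_T\,G_{M\setminus X},\qquad G[X]\subset G_{M\setminus X}\,G_T.\tag{2.1}$$

## 3. Making finger moves simultaneous

In this section $O$ is a $2m$-manifold, $G=G(O)$, and $Y\subset O$ is a fixed proper $m$-dimensional submanifold. The letters $X,X',Z$ also denote proper $m$-dimensional submanifolds.

### 3.1. Boxes

Use coordinates $(s,u,x,y)\in\mathbb R\times\mathbb R\times\mathbb R^{m-1}\times\mathbb R^{m-1}$, and put
$$Q=\{|s|,|u|,|x|,|y|\le1\}.$$

A *box for $X$* is a compact set $B\subset O$ with a coordinate neighbourhood $\Omega=\{|s|,|u|,|x|,|y|<1+\epsilon\}$ in which
$$B=Q,\qquad Y\cap\Omega=\{x=0,\ u=0\},\qquad X\cap\Omega=\{y=0,\ u=c(s,x)\},$$
for some smooth function $c$ with $\sup|c|<1$. The box is *empty* if $X\cap Y\cap B=\emptyset$.

We may always decrease $\epsilon$. Hence these notions depend only on the germ of $X$ along $B$, and finitely many disjoint boxes can be given disjoint charts. If a diffeomorphism $k$ preserves $Y$, it takes boxes for $X$ to boxes for $kX$, and empty boxes to empty boxes.

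To *cut off* a vector field on $\Omega$ means to multiply it by a function that is compactly supported in $\Omega$ and equals $1$ near $Q$. This preserves tangency to submanifolds.

**Lemma 3.1.** *Let $B$ be a finite disjoint union of boxes for $X$. For every open neighbourhood $T$ of $X$ there is $k\in G[X]$ with $kB\subset T$. For every open neighbourhood $T'$ of $Y$ there is $k'\in G[Y]$ with $k'B\subset T'$.*

*Proof.* In each chart, cut off the field $-y\cdot\partial_y-(u-c)\partial_u$. It vanishes on $X$, and its flow contracts $Q$ towards $X\cap Q$. For $Y$ use the field $-x\cdot\partial_x-u\partial_u$. ∎

The next lemma is where the hypothesis $m\ge2$ is used.

**Lemma 3.2 (separation).** *Let $B$ be a finite disjoint union of boxes for $X$, and let $E$ be a finite disjoint union of empty boxes for $X$. Then there is $k\in G[X]\cap G[Y]$ with $kE\cap B=\emptyset$.*

*Proof.* **(a) Any box shrinks towards a square.** In a box of $B$, consider the square $\{x=y=0\}\cap Q$. Choose a smooth function $\lambda(u)$ equal to $1$ on the range of $c$ and to $0$ for $|u|\ge1$. Put
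$$\eta=-x\cdot\partial_x-y\cdot\partial_y-\lambda(u)\,(x\cdot\partial_xc)\,\partial_u .$$
On $X$ we have $\eta(y)=0$ and $\eta(u-c)=0$. On $Y$ we have $\eta(x)=0$ and $\eta(u)=0$. So $\eta$ is tangent to both.

After cutting off, the forward flow maps $Q$ into itself, and $x$ and $y$ decay exponentially there. Let $P$ be the union of the squares. We conclude that elements of $G[X]\cap G[Y]$ carry $B$ into any given neighbourhood of $P$.

**(b) An empty box shrinks towards an arc.** In a box of $E$, consider the arc $\{s=0,\ x=y=0\}\cap Q$. Shrink $\Omega$ so that $X\cap Y\cap\Omega=\emptyset$. Choose a smooth function $\lambda$ on $\Omega$ equal to $1$ on $X$ and to $0$ on $Y\cup\{|u|=1\}$. The field
$$\eta=-s\partial_s-x\cdot\partial_x-y\cdot\partial_y-\lambda\,(s\partial_sc+x\cdot\partial_xc)\,\partial_u$$
is tangent to $X$ and to $Y$.

After cutting off, its forward flow maps $Q$ into itself, and $s,x,y$ decay exponentially there. Let $A$ be the union of the arcs. Then elements of $G[X]\cap G[Y]$ carry $E$ into any given neighbourhood of $A$.

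**(c) The arcs can be moved off the squares.** The set $A\cap(X\cup Y)$ is finite and misses $X\cap Y$. The sets $P\cap X$ and $P\cap Y$ are finite unions of smooth arcs. Since $m\ge2$, they are nowhere dense in $X$ and $Y$ respectively. So there is $g_1\in G[X]\cap G[Y]$, supported near the finite set $A\cap(X\cup Y)$, that moves this set off $P$.

Now $g_1A\cap P$ is a compact subset of $O\setminus(X\cup Y)$. Since $1+2<2m$, general position near this compact set gives a small $g_2\in G_{O\setminus(X\cup Y)}$ with $g_2g_1A\cap P=\emptyset$.

Choose neighbourhoods $V_A$ of $A$ and $V_P$ of $P$ with $g_2g_1V_A\cap V_P=\emptyset$. By (a) and (b) there are $k_B,k_E\in G[X]\cap G[Y]$ with $k_BB\subset V_P$ and $k_EE\subset V_A$. Take $k=k_B^{-1}g_2g_1k_E$. ∎

### 3.2. Generic isotopies

A *finger move on $X$* is a pair $(E,\delta)$ such that

- $E$ is an empty box for $X$;
- $\delta\in G_{\operatorname{int}E}$;
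- $E$ is a box for $\delta X$.

This notion is slightly more general than the usual one. If $k\in G[Y]$, then $(kE,k\delta k^{-1})$ is a finger move on $kX$. If $X'$ agrees with $X$ near $E$, then $(E,\delta)$ is also a finger move on $X'$.

The next lemma is the usual description of a generic isotopy. We give a proof because we need to keep track of elements of $G$, and not just of submanifolds.

**Lemma 3.3.** *Let $f\in G$, and suppose that $X$ and $fX$ are transverse to $Y$. Then one can pass from $1$ to $f$ by finitely many steps $g\rightsquigarrow g'$ of the following types:*

1. *$g'\in G[Y]\,g\,G[X]$;*
2. *$g'=\delta g$, where $(E,\delta)$ is a finger move on $gX$;*
3. *$g'=\delta^{-1}g$, where $(E,\delta)$ is a finger move on $g'X$.*

*Proof.* **Step 1: transverse paths.** Let $(f_t)_{t\in[a,b]}$ be a path in $G$ such that every $X_t=f_tX$ is transverse to $Y$. We claim that
$$f_b\in G[Y]\,f_a\,G[X].$$

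Near each point of $O\times[a,b]$ there is a vector field $\partial_t+\xi_t$, with $\xi_t$ tangent to $O$, that is tangent both to $\bigcup_t X_t\times\{t\}$ and to $Y\times[a,b]$. This is clear away from their intersection. At an intersection point, local defining functions for $X_t$ and $Y$ together form a $t$-dependent chart of $O$, and we take the field that keeps these coordinates constant. Outside the support of the path we can take $\xi_t=0$.

A partition of unity gives a global field of this kind with $\xi_t$ compactly supported. Its flow $h_t$, with $h_a=1$, preserves $Y$ and satisfies $h_tX_a=X_t$. The path $f_t^{-1}h_tf_a$ starts at $1$ and preserves $X$. Thus $f_b\in h_bf_aG[X]$, which proves the claim.

**Step 2: a generic representative.** Represent $f$ by an isotopy $(f_t)$, and define $\Phi:X\times[0,1]\to O$ by $\Phi(p,t)=f_t(p)$. Consider the pairs $(p,t)$ for which $X_t$ meets $Y$ nontransversely at $f_t(p)$. By hypothesis they form a compact subset of $X\times(0,1)$.

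Choose $\mathcal V$ to span the tangent spaces along the support of the isotopy. The map
$$(v,p,t)\mapsto e^{t(1-t)v}f_t(p)$$
is transverse to $Y$ at $v=0$, and hence for all small $v$. Replace $f_t$ by $e^{t(1-t)v}f_t$ for a generic small $v$. Then $\Phi$ is transverse to $Y$.

Now $\Gamma=\Phi^{-1}(Y)$ is a 1-manifold. The critical points of $t|_\Gamma$ correspond exactly to the nontransverse intersections of the $X_t$ with $Y$. They form a compact subset of the interior of $\Gamma$.

Choose a $C^\infty$-small perturbation $\tau(p,t)$ of the function $t$, equal to $t$ outside a compact subset of $O\times(0,1)$, such that $\tau|_\Gamma$ is Morse with distinct critical values. The map $(p,t)\mapsto(p,\tau(p,t))$ is a diffeomorphism of $O\times[0,1]$. Write its inverse as $(p,t)\mapsto(p,\sigma(p,t))$.

Then $p\mapsto f_{\sigma(p,t)}(p)$ is an isotopy. It represents $f$, as one sees by interpolating linearly between $\sigma$ and $t$. After this replacement $\Phi$ is still transverse to $Y$, and $t|_\Gamma$ has finitely many critical points, all nondegenerate and with distinct values.

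By Step 1, it remains to cross a single critical time $t_0$. Let $q$ be the corresponding point of tangency.

**Step 3: a normal form.** Since $\Phi$ is transverse to $Y$, the space $T_qX_{t_0}\cap T_qY$ is a line. Choose coordinates centred at $q$ with
$$Y=\{x=0,\ u=0\},\qquad T_qX_{t_0}=\{y=0,\ u=0\}.$$
For $t$ near $t_0$, the submanifold $X_t$ is locally a graph $y=a_t(s,x)$, $u=b_t(s,x)$. Replace the coordinates $y$ and $u$ by
$$y-a_t(s,x)\qquad\text{and}\qquad u-b_t(s,x)+b_t(s,0).$$
The equations of $Y$ are unchanged. The submanifold $X_t$ becomes $\{y=0,\ u=d(s,t)\}$, where $d(s,t)=b_t(s,0)$.

At $(0,t_0)$ we have $d=\partial_sd=0$. Transversality of $\Phi$ gives $\partial_td\ne0$ there. Since $\Gamma$ is locally the curve $\{d=0\}$, nondegeneracy gives $\partial_s^2d\neq0$.

Apply the Morse lemma with parameters. After a $t$-dependent change of $s$, and possibly a change of sign of $u$, we have $d=s^2+\mu(t)$ with $\mu(t_0)=0$ and $\mu'(t_0)\ne0$. Use $-\mu$ as the new time variable. This may reverse time, which only exchanges types (2) and (3).

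We now have local parametrisations $j_t$ of $O$, for $t$ near $0$, in which
$$Y=\{x=0,\ u=0\},\qquad X_t=\{y=0,\ u=s^2-t\}.\tag{3.1}$$
The field $(\partial_tj_t)\circ j_t^{-1}$ is tangent to $Y$. Multiply it by a bump function equal to $1$ near $q$ and integrate. This gives a path $h_t$ in $G[Y]$ with $h_0=1$ and $h_tj_0=j_t$ near the origin, for small $t$.

Replace $f_t$ by $h_t^{-1}f_t$ for small $t$. This does not change the double cosets $G[Y]f_tG[X]$. We may therefore assume that (3.1) holds in one fixed chart.

**Step 4: crossing the tangency.** In this chart let $E=\{|s|,|u|,|x|,|y|\le r\}$, with $r<1$ small. Let $\rho\ge0$ be supported in $\operatorname{int}E$ and equal to $1$ near $q$. Let $\psi_t$ be the flow of $-\rho\,\partial_u$.

The flow preserves $E$ and the coordinates $s,x,y$. So near $E$ the submanifold $\psi_tX_0$ is a graph $\{y=0,\ u=c_t(s,x)\}$ with $\sup|c_t|<r$. After rescaling, $E$ is a box for $\psi_tX_0$. For $t<0$ we have $c_t(s,0)\geq s^2$ and $c_t(0,0)>0$, so the box is empty. Thus, for $\epsilon>0$, the pair $(E,\psi_{2\epsilon})$ is a finger move on $\psi_{-\epsilon}f_0X$.

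Fix $t=\pm\epsilon$, with $\epsilon$ small. Consider the path $\tau\mapsto\psi_{t-\tau}f_\tau$, for $\tau$ between $0$ and $t$. It joins $\psi_tf_0$ to $f_t$.

On a neighbourhood of $q$ independent of $\epsilon$, the submanifold $\psi_{t-\tau}X_\tau$ equals $\{y=0,\ u=s^2-t\}$. This is transverse to $Y$, because $t\ne0$. Outside that neighbourhood, $\psi_{t-\tau}X_\tau$ is also transverse to $Y$. Indeed, it is a small perturbation of $X_0$ within a fixed compact set, and $q$ is the only tangency of $X_0$ with $Y$.

By Step 1, the steps
$$f_{-\epsilon}\rightsquigarrow\psi_{-\epsilon}f_0\rightsquigarrow\psi_{\epsilon}f_0\rightsquigarrow f_\epsilon$$
have types (1), (2) and (1) respectively. ∎

### 3.3. Two systems suffice

A *system on $X$* is a finite, possibly empty, family of finger moves $(B_i,\beta_i)$ on $X$ with pairwise disjoint boxes. We denote it by $(B,\beta)$, where $B=\bigcup B_i$ and $\beta=\prod\beta_i$. Then $\beta\in G_{\operatorname{int}B}$, and each $B_i$ is a box for $\beta X$.

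**Proposition 3.4.** *Let $f\in G$, and suppose that $X$ and $fX$ are transverse to $Y$. Then*
$$f\in G[Y]\;\gamma^{-1}\beta\;G[X],$$
*where $(B,\beta)$ is a system on $X$ and $(C,\gamma)$ is a system on $\gamma^{-1}\beta X$.*

The sets $B$ and $C$ are allowed to intersect.

*Proof.* Let $\mathcal S$ be the union of all double cosets of this form. It contains $1$ and is closed under steps of type (1). By Lemma 3.3 it suffices to treat a step
$$g\rightsquigarrow g'=\delta^{\pm1}g$$
of type (2) or (3), with box $E$ and with $g\in\mathcal S$.

Write $g=h\gamma^{-1}\beta h'$ with $h\in G[Y]$ and $h'\in G[X]$. Multiply $g$ and $g'$ by $h^{-1}$ on the left and by $h'^{-1}$ on the right. Replace $(E,\delta)$ by $(h^{-1}E,h^{-1}\delta h)$. We may thus assume that $g=\gamma^{-1}\beta$. Put
$$X'=gX,\qquad Z=\beta X=\gamma X'.$$

For either type of step, $E$ is a box for $X'$. The boxes of $C$ are empty boxes for $X'$. Applying Lemma 3.2 and taking an inverse gives $k\in G[X']\cap G[Y]$ with $kE\cap C=\emptyset$. Replacing $(E,\delta)$ by $(kE,k\delta k^{-1})$ gives a step of the same type from $g$, with endpoint
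$$k\delta^{\pm1}k^{-1}g=k\,g'\,(g^{-1}k^{-1}g)\in G[Y]\,g'\,G[X].$$
So we may also assume that $E\cap C=\emptyset$. In particular $\delta$ commutes with $\gamma$.

*Type (3).* Here $g'=(\gamma\delta)^{-1}\beta$. The submanifold $g'X=\delta^{-1}X'$ agrees with $X'$ near $C$. So $(C,\gamma)$ is a system on $g'X$, and hence so is $(C\cup E,\gamma\delta)$. Therefore $g'\in\mathcal S$.

*Type (2).* Here $g'=\gamma^{-1}\delta\beta$. Since $E\cap C=\emptyset$, the pair $(C,\gamma)$ is a system on $\delta X'=g'X$, and $(E,\delta)$ is a finger move on $\gamma X'=Z$.

The boxes of $B$ are boxes for $Z$, and $E$ is an empty box for $Z$. Lemma 3.2 gives $l\in G[Z]\cap G[Y]$ with $lE\cap B=\emptyset$. Put
$$\delta'=l\delta l^{-1},\qquad \gamma'=l\gamma l^{-1}.$$
Then $(lE,\delta')$ is a finger move on $Z$. It is also a finger move on $X$, because $X$ and $Z$ agree outside $B$. Hence $(B\cup lE,\delta'\beta)$ is a system on $X$. Moreover
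$$\gamma'^{-1}\delta'\beta=l\,g'\,(\beta^{-1}l^{-1}\beta)\in G[Y]\,g'\,G[X].$$
Finally, $(lC,\gamma')$ is a system on $lg'X=\gamma'^{-1}\delta'\beta X$. Therefore $g'\in\mathcal S$. ∎

## 4. Eight thin factors

Call a $2m$-manifold $U$ *thin* if it contains a compact set $K$ of dimension at most $m-1$ with the following property: every compact subset of $U$ can be carried into any given neighbourhood of $K$ by an element of $G(U)$. We call $K$ a *spine*. Thinness is invariant under diffeomorphisms.

A *multiball* is a manifold diffeomorphic to a finite disjoint union of copies of $\mathbb R^n$. A multiball is thin, with a finite spine.

**Theorem 4.1.** *Let $\dim M=2m\ge4$. Every $f\in G(M)$ can be written as $f=g_1\cdots g_8$ with $g_i\in G_{U_i}$, where the $U_i\subset M$ are thin open sets and four of them are multiballs.*

*Proof.* An isotopy representing $f$ is supported in the interior of a compact codimension-zero submanifold $W$, possibly without boundary. We may assume that $M=\operatorname{int}W$.

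**Step 1: Morse theory.** Choose a Morse function $F:W\to[0,n+1]$ such that $\partial W=F^{-1}(n+1)$ is a regular level and each critical point of index $i$ has value $i$ [Mi2, §4]. Use a metric that is Euclidean in Morse charts. Let $\phi_t$ be the downward gradient flow, slowed down near $\partial W$ so that it is complete on $M$.

The ascending manifold of a critical point of index $i$ is the set of points flowing down to it. It is an embedded copy of $\mathbb R^{n-i}$. Let $L$ be the union of the ascending manifolds for indices greater than $m$. Let $D$ be the union of those for index $m$. Put $N=M\setminus L$. For $0<\epsilon<1$ we have
$$N=\bigcup_{t\ge0}\phi_{-t}\{F<m+\epsilon\},\qquad N\setminus D=\bigcup_{t\ge0}\phi_{-t}\{F<m-\tfrac12\}.$$
We record three facts.

(i) *$L$ is closed and has dimension at most $m-1$.* This is immediate.

(ii) *$D$ is a proper $m$-dimensional submanifold of $N$, and it has a multiball neighbourhood in $N$.* For small $\epsilon$, the set $D\cap\{F<m+\epsilon\}$ is a union of disjoint discs about the critical points of index $m$, properly embedded in $\{F<m+\epsilon\}$. Since $D$ is invariant under the flow, it is a proper submanifold of $N$. It has finitely many components, each a copy of $\mathbb R^m$. So its normal bundle is trivial, and an open tubular neighbourhood is a multiball.

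(iii) *$N\setminus D$ is thin.* Put
$$K=\bigcap_{t\ge0}\phi_t\{F\le m-\tfrac12\}.$$
This is a nested intersection of compact sets. The backward orbit of a point of $K$ converges to a critical point of index at most $m-1$. So $K$ lies in the union of the descending manifolds of those points, and $\dim K\le m-1$. For large $t$, the map $\phi_t$ carries a given compact subset of $N\setminus D$ into a given neighbourhood of $K$. Cutting off the flow outside the track of that compact set gives an element of $G(N\setminus D)$ with the same effect.

**Step 2: reduction to $N$.** Let $(f_t)$ represent $f$ and be supported in a compact set $S$. By (i), the compact set $\bigcup_tf_t(L\cap S)$ has dimension at most $m$. Since $m+(m-1)<n$, general position gives $\theta_0\in G(M)$ such that this set misses $\theta_0L$. By Lemma 2.2,
$$f\in G_{\theta_0N}\,G_N=(\theta_0G_N\theta_0^{-1})\,G_N .$$
It therefore suffices to write every $a\in G(N)$ as a product of four elements supported in thin open sets, two of which are multiballs.

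**Step 3: four factors in $N$.** Let $O$ be a relatively compact open subset of $N$ containing the support of an isotopy representing $a$. By general position there is $\theta\in G(N)$ such that $D'=\theta D$ is transverse to both $D$ and $aD$ at all points of $\overline O$.

Apply Proposition 3.4 in $O$, with $X=D\cap O$ and $Y=D'\cap O$. Extend all isotopies by the identity. In $G(N)$ we obtain
$$a=h\,\gamma^{-1}\beta\,h',$$
where
$$h\in G[D'],\qquad \gamma\in G_{\operatorname{int}C},\qquad \beta\in G_{\operatorname{int}B},\qquad h'\in G[D].$$
Here $B$ and $C$ are finite disjoint unions of boxes in $N$, for $D$ and $\gamma^{-1}\beta D$ respectively, with $D'$ in the role of $Y$.

Let $T_0$ be a multiball neighbourhood of $D$, as in (ii). Lemma 3.1, applied in $N$, gives $k\in G[D]$ with $kB\subset T_0$. Then $T=k^{-1}T_0$ is a multiball containing $D\cup B$. In the same way there is a multiball $T'$ containing $D'\cup C$. By (2.1),
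$$h\gamma^{-1}\in G_{N\setminus D'}\,G_{T'},\qquad \beta h'\in G_T\,G_{N\setminus D}.$$
Hence
$$a\in G_{N\setminus D'}\,G_{T'}\,G_T\,G_{N\setminus D}.$$
The sets $N\setminus D$ and $N\setminus D'=\theta(N\setminus D)$ are thin by (iii). ∎

## 5. Commuting conjugates

The following identities are standard; compare [BIP, T1, Ko].

**Lemma 5.1.** *The following hold in any group.*

1. *Let $H$ be a subgroup such that the conjugates $\varphi^jH\varphi^{-j}$, $0\le j\le\ell$, commute pairwise. Then every product of $\ell$ commutators of elements of $H$ has the form $[p,\varphi]\,[a,b]$.*
2. *If $\psi a\psi^{-1}$ commutes with $b$, then $[a,b]$ is a product of four conjugates of $\psi^{\pm1}$.*

*Proof.* (1) Write $z^{(j)}=\varphi^jz\varphi^{-j}$. Let $f=c_1\cdots c_\ell$, where $c_j=[a_j,b_j]$ and $a_j,b_j\in H$. Put $r_j=c_{j+1}\cdots c_\ell$, so that $r_0=f$ and $r_\ell=1$. Define
$$p=\prod_{j=0}^{\ell-1}r_j^{(j)},\qquad a=\prod_{j=1}^{\ell}a_j^{(j)},\qquad b=\prod_{j=1}^{\ell}b_j^{(j)}.$$
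Since $r_jr_{j-1}^{-1}=c_j^{-1}$, we get
$$[p,\varphi]=f\prod_{j=1}^{\ell}(c_j^{-1})^{(j)}=f\,[a,b]^{-1}.$$

(2) The hypothesis gives $[a,b]=[[a,\psi],b]$. The element $[a,\psi]$ is a product of two conjugates of $\psi^{\pm1}$, so $[[a,\psi],b]$ is a product of four. ∎

For $f\in G(M)$, let $\|f\|$ be the least number of factors needed to write $f$ as a product of elements of subgroups $G_T$, with $T\subset M$ a multiball. This function is subadditive, symmetric and conjugation-invariant.

**Lemma 5.2.** *Let $K\subset M$ be compact, of dimension at most $m-1$, and let $\ell\ge1$. There are an open neighbourhood $V$ of $K$ and an element $\varphi\in G(M)$ such that $V,\varphi V,\dots,\varphi^\ell V$ are pairwise disjoint and $\|\varphi\|\le n+1$.*

*Proof.* Choose $\mathcal V$ to span the tangent spaces along $K$. Since $2(m-1)<n$, almost every small $v\in\mathcal V$ satisfies $e^{jv}K\cap K=\emptyset$ for $j=1,\dots,\ell$. The same then holds for a neighbourhood $V$ of $K$. Take $\varphi=e^v$.

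It remains to show that $\|e^v\|\le n+1$ for all small $v$. The supports of the fields in $\mathcal V$ lie in one compact set $S$. Cover $S$ by multiballs $T_0,\dots,T_n$. For example, take a handle decomposition of a compact neighbourhood of $S$, ordered by index, and let $T_j$ be a slight enlargement of the union of the $j$-handles.

Choose functions $\rho_j\geq 0$, compactly supported in $T_j$, whose sum is $1$ on $S$. Put
$$\chi_j=\rho_0+\dots+\rho_j,\qquad \chi_{-1}=0,\qquad F_{j,t}(p)=e^{t\chi_j(p)v}(p).$$
For small $v$, each $(F_{j,t})_t$ is an isotopy. We have $F_{-1,t}=\mathrm{id}$ and $F_{n,t}=e^{tv}$. The isotopy $F_{j-1,t}^{-1}F_{j,t}$ is supported in $\operatorname{supp}\rho_j$. This gives the required factorisation. ∎

**Lemma 5.3.** *If $U$ is thin, then every $f\in G(U)$ is a product of two commutators in $G(U)$, and $\|f\|\le6(n+1)$.*

*Proof.* Let $C\subset U$ be compact and let $\ell\geq1$. Apply Lemma 5.2 in $U$ to a spine. Conjugate the resulting element using an element that carries a compact neighbourhood of $C$ into $V$. We obtain $\varphi\in G(U)$, with $\|\varphi\|\le n+1$, such that the images of a neighbourhood of $C$ under $1,\varphi,\dots,\varphi^\ell$ are pairwise disjoint.

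By Theorem 2.1, $f$ is a product of some number $\ell$ of commutators. Their entries are represented by isotopies supported in one compact set $C$. Lemma 5.1(1) now gives $f=[p,\varphi][a,b]$, and $\|[p,\varphi]\|\le2(n+1)$.

Apply the first paragraph again, to a compact set supporting $a$ and $b$. Lemma 5.1(2) then gives $\|[a,b]\|\le4(n+1)$. ∎

**Proof of Theorem A.** Write $f=g_1\cdots g_8$ as in Theorem 4.1, and let $K_i$ be a spine of $U_i$. By Theorem 2.1, $g_i$ is a product of $\ell_i$ commutators of isotopies supported in a compact set $C_i\subset U_i$.

Apply Lemma 5.2 with $K=K_1\cup\dots\cup K_8$ and $\ell=\sum\ell_i$, obtaining $V$ and $\varphi$. Choose $k_i\in G_{U_i}$ with $k_iC_i\subset V$. Then
$$f'=\prod_{i=1}^8k_ig_ik_i^{-1}$$
is a product of $\ell$ commutators in $G_V$. By Lemma 5.1(1), it is a product of two commutators in $G(M)$. The same is true of its conjugate
$$f''=k_1^{-1}f'k_1=g_1\prod_{i=2}^8d_ig_id_i^{-1},\qquad d_i=k_1^{-1}k_i .$$

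For $i=2,\dots,8$, substitute $g_i=[g_i,d_i]\,d_ig_id_i^{-1}$ into $f=g_1\cdots g_8$. Move the seven commutators to the left, which only conjugates them. This writes $f$ as a product of seven commutators and $f''$. So $f$ is a product of nine commutators.

A quasimorphism is uniformly bounded on commutators, so the last assertion follows. ∎

**Proof of Theorem B.** By Theorem 4.1 and Lemma 5.3, every $f\in G(M)$ satisfies
$$\|f\|\le4\cdot6(n+1)+4=24n+28 .$$

Since $M$ is connected, a compact subset of a multiball can be carried into any nonempty open set by an element of $G(M)$. To see this, shrink it towards the finitely many centres, and move the centres into the open set. In particular such a compact set lies in an open subset diffeomorphic to $\mathbb R^n$. This proves (1).

For (2), choose a nonempty open set $V$ with $gV\cap V=\emptyset$. Let $T$ be a multiball. By Lemma 5.3, an element of $G_T$ is a product of two commutators whose entries are supported in a compact subset of $T$. After conjugation, these entries are supported in $V$. By Lemma 5.1(2), the image of the element in $\mathrm{Diff}_c(M)_0$ is a product of eight conjugates of $g^{\pm1}$. So $8(24n+28)=192n+224$ conjugates suffice for $f$.

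Finally, any conjugation-invariant norm $\nu$ satisfies $\nu(f)\le(192n+224)\,\nu(g)$ for all $f$. ∎

## 6. Consequences

**Proof of Corollary C.** Even dimensions $n\ge4$ are covered by Theorem B, and odd dimensions by [T2]. The case of surfaces is the result recalled in the introduction [BIP, BHW, KK, Bö]. ∎

**Proof of Corollary D.** Bundles with the connected structure group $\mathrm{Diff}_0(M)$ over a closed oriented surface of genus $h$ are classified by an element
$$z\in\pi_1\mathrm{Diff}_0(M)=\ker\big(G(M)\to\mathrm{Diff}_0(M)\big).$$
For the flat bundle with holonomies $a_1,b_1,\dots,a_h,b_h$, this element is $\prod[\tilde a_i,\tilde b_i]$, up to a sign convention. Here tildes denote lifts to $G(M)$ [Mi1]. By Theorem A, every $z$ has this form when $h\ge9$.

Let $\chi:\pi_1\mathrm{Diff}_0(M)\to\mathbb R$ be a nonzero homomorphism. The associated class takes the value $\chi(z)$ on a flat bundle with invariant $z$. It therefore takes arbitrarily large values on flat bundles over the surface of genus $9$. This is impossible for a bounded class. ∎

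**Corollary 6.1 (finite regularity).** *Let $M$ have even dimension $n\ge4$, and let $1\le r<\infty$ with $r\ne n+1$. Every element of $\mathrm{Diff}^r_c(M)_0$ is a product of $12$ commutators. If $M$ is connected, this group is uniformly simple.*

*Proof.* Let $f\in\mathrm{Diff}^r_c(M)_0$. As in Theorem 4.1, we factor $f$ inside the interior of a compact submanifold, and we use the sets $L$ and $D$ from that proof. Smoothing an isotopy gives $f=f'f''$, where $f''\in\mathrm{Diff}_c(M)_0$, and $f'$ is supported in a fixed compact set $S$ and is as $C^1$-close to the identity as we wish.

Put $\Lambda=L\cup D$. For generic $\theta$, the compact set $S\cap\Lambda\cap\theta\Lambda$ consists of transverse intersection points of $D$ with $\theta D$. It is therefore finite. So $S$ is covered by three thin open sets: the complement of $\Lambda$, the complement of $\theta\Lambda$, and a multiball.

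By the usual partition-of-unity fragmentation, a sufficiently $C^1$-small $f'$ is a product of three elements supported, with their isotopies, in these sets. Theorem 4.1 applies to $f''$. Thus $f$ is a product of eleven factors supported in thin sets.

By Mather's theorem [Ma], $\mathrm{Diff}^r_c(U)_0$ is perfect for every $n$-manifold $U$ when $r\ne n+1$. The arguments of Section 5 now apply in $\mathrm{Diff}^r_c(M)_0$, with this theorem in place of Theorem 2.1 and eleven factors in place of eight. They give $10+2=12$ commutators, and uniform simplicity when $M$ is connected. ∎

For noncompact $M$, let $\mathrm{Diff}(M)_0$ be the group of time-one maps of smooth isotopies with arbitrary support. Because the constant in Theorem A is absolute, the splitting method used in [FRY] now applies to every open manifold of even dimension at least four.

**Corollary 6.2 (arbitrary supports).** *If $M$ has even dimension $n\geq4$, then every element of $\mathrm{Diff}(M)_0$ is a product of $18$ commutators.*

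*Proof.* Let $(f_t)$ be an isotopy with arbitrary support, and let $w:M\to[0,\infty)$ be a proper smooth function. Choose $c_1<c_2<\cdots$ tending to infinity such that
$$f_t^{\pm1}\{w\le c_i\}\subset\{w<c_{i+1}\}\qquad\text{for all } t \text{ and } i .$$
Put $L=\bigcup_i w^{-1}(c_{2i})$ and $L'=\bigcup_i w^{-1}(c_{2i-1})$. The track of $w^{-1}(c_{2i})$ is a compact subset of $\{c_{2i-1}<w<c_{2i+1}\}$.

Cut off the generating field in each of these slabs, as in Lemma 2.2. This gives $f_t=a_tb_t$, where $a_t$ is the identity near $L'$ and $b_t$ is the identity near $L$. Each of $(a_t)$ and $(b_t)$ is therefore a product of isotopies compactly supported in the members of a locally finite family of disjoint open sets.

Apply Theorem A in each of these open sets, and multiply the corresponding entries of the commutators. This writes each of $a_1$ and $b_1$ as a product of nine commutators in $\mathrm{Diff}(M)_0$. ∎
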